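\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\C{\mathbb{C}}
\def\S{\mathbb{S}}
\def\disk{\mathbb{D}}
\def\Cc{\widehat{\C}}
\def\T{\mathcal{T}}
\def\RR{\mathcal{R}}
\def\Conn{\mathcal{C}}
\def\ol{\overline}
\def\sm{\setminus}
\def\phi{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Newton Maps with Infinite Critical Orbits]{A Classification of Newton Maps Beyond the Postcritically Finite Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which infinite sequences of plane graphs occur as the Newton graphs of a Newton map, and we show that the polynomials describing its renormalization can be prescribed freely. The degree is arbitrary, and nothing is assumed about critical orbits outside the basins of the roots. Combined with the rigidity theorem of Drach and Schleicher, this classifies all attracting-critically-finite Newton maps in terms of graphs and polynomials.

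The main tools are a compactness theorem for Newton maps and a degree argument for the surjectivity of straightening.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

To classify a family of rational maps, one needs an invariant that distinguishes its members and a description of the values this invariant takes. For postcritically finite maps, Thurston's theorem helps with both tasks. When critical orbits are infinite, the two tasks call for different methods.

For Newton maps of polynomials, the first task is handled by the rigidity theorem of Drach and Schleicher \cite{DS}. This paper carries out the second. Throughout, $f(z)=z-p(z)/p'(z)$ is a Newton map of degree $d\geq 3$, and we work under the normalization
\begin{equation}
\tag{$\star$}\label{Star}
\text{every critical point in the basin of a root has finite orbit.}
\end{equation}
Such maps are called \emph{attracting-critically-finite}. A surgery inside the basins of the roots brings any Newton map into this form without changing it, up to quasiconformal conjugacy, near the complement of these basins \cite[Section 3]{DMRS}, \cite[Section 2]{DLSS}.

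\begin{definition}[Newton Tower]
Let $f$ satisfy \eqref{Star}. Its \emph{channel diagram} $\Delta$ is the graph formed by the fixed internal rays that join the roots to $\infty$. The \emph{Newton graph} $\Delta_n$ is the component of $f^{-n}(\Delta)$ containing $\Delta$. We call the sequence $(\Delta_n)_{n\geq 0}$, with the action of $f$, the \emph{Newton tower} of $f$.
\end{definition}

We begin with an estimate showing that a single level of the tower prevents degeneration.

\begin{theorem}[Bounded Geometry]
\label{Thm_Bounded}
Let $f$ be a Newton map of degree $d$ that satisfies \eqref{Star}, and suppose that $\Delta_N\sm\{\infty\}$ is connected. Then the ratio of any two distances between distinct roots is bounded in terms of $d$ and $N$ alone.
\end{theorem}

In Definition \ref{Def_Tower} we list five combinatorial conditions on a sequence of graphs with dynamics, and call a sequence satisfying them an \emph{abstract Newton tower}. A critical point that never joins the graphs is recorded by a nested sequence of faces, a \emph{critical nest}. The essential condition is that no iterate of a critical nest stays attached to $\infty$. The critical nests that land on a periodic critical nest, together with their iterates, form a finite mapping schema $S$. We write $\Conn(S)$ for the connectedness locus of monic centered polynomials over $S$. If $S$ is empty, we call the tower \emph{non-renormalizable} and regard $\Conn(S)$ as a point. For each tower we fix a marking, which removes the finite ambiguity in straightening. Precise definitions are in Sections \ref{Sec_Straight} and \ref{Sec_Tower}.

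\begin{theorem}[From Maps to Towers]
\label{Thm_Tower}
The Newton tower of a Newton map $f$ that satisfies \eqref{Star} is an abstract Newton tower. If $S$ is its schema, then $f$ has a polynomial-like restriction over $S$, which straightens to an element $\chi(f)\in\Conn(S)$.
\end{theorem}

Theorem \ref{Thm_Tower} essentially restates results of \cite{DMRS,DLSS}. Its converse is our main result.

\begin{theorem}[From Towers to Maps]
\label{Thm_Realization}
Let $\T$ be an abstract Newton tower of degree $d\geq 3$ with schema $S$, and let $P\in\Conn(S)$. Then there is a Newton map $f$ of degree $d$ that satisfies \eqref{Star}, whose Newton tower is equivalent to $\T$, and for which $\chi(f)=P$.
\end{theorem}

The critical nests of $\T$ may be recurrent in any manner, and $P$ may have Cremer points or be infinitely renormalizable. The proof uses no rigidity theorem for postcritically infinite maps. Adding the uniqueness statement of \cite{DS} gives the following.

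\begin{corollary}[Classification]
\label{Cor_Classification}
Every pair $(\T,P)$ as above determines exactly one affine conjugacy class of Newton maps satisfying \eqref{Star}, and every such class arises in this way. In particular, the non-renormalizable classes are in bijection with the equivalence classes of non-renormalizable abstract Newton towers.
\end{corollary}

Applied to one explicit tower in each degree, Theorem \ref{Thm_Realization} also shows that the polynomial part of the invariant involves all of polynomial dynamics with connected Julia set.

\begin{corollary}[All Polynomials Occur]
\label{Cor_All}
Every polynomial of degree $d-1\geq 2$ with connected Julia set is hybrid equivalent to a restriction of the second iterate of a Newton map of degree $d$.
\end{corollary}

Newton graphs were introduced by R\"uckert \cite{Ru}, who used them to classify postcritically fixed Newton maps; the published version is joint with Drach, Mikulich and Schleicher \cite{DMRS}. In our terms, these are the towers without critical nests. Lodge, Mikulich and Schleicher \cite{LMS} classified all postcritically finite Newton maps. To our knowledge, this is the most general earlier classification in arbitrary degree; it concerns countably many conjugacy classes. Cubic Newton maps form a one-dimensional family whose structure is known in much more detail, through work of Tan Lei \cite{TL} and of Roesch, Wang and Yin \cite{RWY}. In all degrees, puzzles and renormalizations were constructed by Drach, Lodge, Schleicher and Sowinski \cite{DLSS}, and rigidity was proved in \cite{DS} and, for non-renormalizable maps, by Roesch, Yin and Zeng \cite{RYZ}. These results start from given maps and do not say which combinatorics occur.

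Several of our ideas have precedents. Kiwi \cite{Ki} realized laminations of polynomials by limits of postcritically finite maps. Perturbations of graphs for Newton maps were studied by Gao \cite{Ga} and by Gao and Nie \cite{GN}. Douady and Hubbard \cite{DH1} proved surjectivity of quadratic straightening by a winding number argument. In higher degree straightening can be discontinuous, so that argument does not apply directly. For primitive hyperbolic polynomials, surjectivity was conjectured by Inou and Kiwi \cite{IK} and proved by Shen and Wang \cite{SW} by quasiconformal surgery. We instead recover a degree argument by damping the Beltrami coefficient. Our last step, tuning at finite depth and passing to a limit, follows the plan used for polynomials by Wang \cite{Wa}.

\smallskip
Section \ref{Sec_Limits} contains the proof of Theorem \ref{Thm_Bounded} and a criterion for Newton graphs to survive in a limit. Section \ref{Sec_Straight} treats straightening in compact families and does not involve Newton maps. Abstract towers are defined in Section \ref{Sec_Tower}, where we prove Theorem \ref{Thm_Tower}. Theorem \ref{Thm_Realization} and its corollaries are proved in Section \ref{Sec_Real}.

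\subsection{Notation}
We write $f^n$ for the $n$-th iterate. Under \eqref{Star}, all roots of $p$ are simple. The critical points of $f$, with multiplicity, are then the $d$ roots and the zeros $c_1,\dots,c_{d-2}$ of $p''$. The immediate basin $U_\xi$ of a root $\xi$ has a B\"ottcher map $\phi_\xi:\disk\to U_\xi$ conjugating $z\mapsto z^{k_\xi}$ to $f$. It carries $k_\xi-1$ fixed rays, and $\xi$ is its only point with finite orbit. We call $f$ \emph{normalized} if $0$ and $1$ are roots.

Let $B_0$ be the union of the closed disks $\phi_\xi(\{|z|\leq 1/2\})$. By \eqref{Star}, each component of $f^{-n}(B_0)$ is a closed disk around a single preimage of a root. Let $B_n$ be the union of those components that meet $\Delta_n$. Then $B_n$ lies in the interior of $B_{n+1}$.

Graphs are finite, connected and embedded in the oriented sphere. A \emph{face} is a complementary component, and a \emph{corner} is a local sector at a vertex between consecutive edges. A face is \emph{unbounded} if it has $\infty$ on its boundary. An \emph{equivalence} of graphs with dynamics is an isomorphism that preserves the cyclic order at each vertex and commutes with the dynamics on vertices and edges. An isomorphism preserving cyclic orders is determined by the image of one directed edge. It is also determined by the images of three vertices, since automorphisms are induced by rotations of the sphere.

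%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Limits of Newton Graphs}
\label{Sec_Limits}

Across a wide annulus without roots, pulling back the channel diagram creates nothing new.

\begin{lemma}[Gaps]
\label{Lem_Gap}
For all $d$ and $n$ there is $A>1$ with the following property. Let $f$ be a Newton map of degree $d$ satisfying \eqref{Star}, let $\xi$ be a root and $r>0$. Suppose that at least two roots lie in $\{|z-\xi|\leq r/A\}$ and none in $\{r/A<|z-\xi|<Ar\}$. Then every point of $f^{-n}(\Delta)$ on the circle $\{|z-\xi|=r\}$ belongs to $\Delta$.
\end{lemma}
\begin{proof}
We may take $\xi=0$ and $r=1$. Let $\nu\geq 2$ be the number of roots in the small disk. As $A\to\infty$, the function $p'/p-\nu/z$ tends to zero on compact subsets of $\C\sm\{0\}$, uniformly in $f$. So $f$ is close to $z\mapsto(1-1/\nu)z$. Given $b>1$, for large $A$ the map $f^n$ is therefore injective on $\{1/b\leq|z|\leq b\}$ and sends the unit circle into $\{2^{-n-1}\leq|z|\leq 1\}$.

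Let $|z|=1$ and $w=f^n(z)\in\Delta$. Then $w$ lies on a fixed ray in some $U_\eta$, and there is a point $z'$ on the same ray with $f^n(z')=w$. Put $k=k_\eta^n$ and $t=|\phi_\eta^{-1}(z')|$. The hyperbolic distance in $U_\eta$ from $z'$ to $w$ is
\[
\log\frac{(1+t)(1-t^k)}{(1-t)(1+t^k)}\leq\log(2k)\leq\log(2d^n)\;.
\]
The simply connected domain $U_\eta\subset\C$ omits a root $\xi'$ with $|\xi'|\leq 1/A$. By Koebe's theorem, its hyperbolic density at $\zeta$ is at least $1/(2|\zeta-\xi'|)$. Hence
\[
(2d^n)^{-2}\leq\frac{|z'-\xi'|}{|w-\xi'|}\leq(2d^n)^2\;.
\]
For large $A$ this gives $1/b\leq|z'|\leq b$, with $b$ depending only on $d$ and $n$. Injectivity of $f^n$ now yields $z=z'\in\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Bounded}]
Take $A$ from Lemma \ref{Lem_Gap} with $n=N$. Let $\xi$ belong to a closest pair of roots, and let $r_1\leq\dots\leq r_{d-1}$ be its distances to the other roots. If $r_{j+1}\geq A^2r_j$, then the lemma applies to the circle of radius $Ar_j$ around $\xi$, and this circle separates two roots. Join them by a simple path in $\Delta_N\sm\{\infty\}$. Since every edge of $\Delta$ ends at $\infty$, the path meets $\Delta$ only in roots. It thus crosses the circle outside $\Delta$, a contradiction. Hence $r_{d-1}\leq A^{2d}r_1$.
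\end{proof}

In the next two lemmas, $c_{1,k},\dots,c_{d-2,k}$ are the zeros of $p''$ for the map $f_k$.

\begin{lemma}[Persistence]
\label{Lem_Persist}
Let $f_k\to f$ be Newton maps of degree $d$, all satisfying \eqref{Star}, with $c_{i,k}\to c_i$. Suppose there is $J$ such that $f_k^J(c_{i,k})$ is a fixed point for all $k$ whenever $c_i$ is eventually fixed under $f$. Then for each $n$ and large $k$ there are homeomorphisms $h_k$ of $\Cc$, tending to the identity, that induce equivalences $\Delta_n(f)\to\Delta_n(f_k)$ and send $B_j(f)$ to $B_j(f_k)$ for $j\leq n$.
\end{lemma}
\begin{proof}
For a fixed point $\zeta$ of $f$, let $\zeta_k$ be the nearby fixed point of $f_k$. We claim that if $f^j(c_i)=\zeta$ for some $j\geq0$, then $f_k^j(c_{i,k})=\zeta_k$ for large $k$. Indeed, this point tends to $\zeta$ and is mapped to $\zeta_k$ by $f_k^J$. If $\zeta=\infty$, the claim follows because $f_k^J$ is injective on a fixed neighborhood of $\infty$. If $\zeta$ is a root, it follows because the point lies in $U_{\zeta_k}$ and has finite orbit.

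The case $j=0$ shows that the local degrees at corresponding roots agree. So the B\"ottcher maps, suitably chosen, converge locally uniformly on $\disk$, and the fixed rays converge on compact parts. Let $D$ be a small disk around $\infty$ that is mapped into itself by the local inverse branches of the $f_k$. For large $k$, a fundamental segment of each fixed ray, with parameter interval independent of $k$, lies in $D$. The rest of the ray towards $\infty$ consists of pull-backs of this segment and also lies in $D$. Thus the edges of $\Delta(f_k)$ converge uniformly to those of $\Delta(f)$.

By the claim, a small disk around $\zeta$ contains no critical value of $f_k^n$ other than $\zeta_k$. Each component of its preimage therefore contains exactly one preimage of $\zeta_k$. This matches the vertices of $f^{-n}(\Delta(f))$ with those of $f_k^{-n}(\Delta(f_k))$. By \eqref{Star}, $f^n$ has no critical values in the interior of an edge of $\Delta$. Hence the $d^n$ lifts of each edge converge on compact parts, while their ends stay in small neighborhoods of the vertices. So they converge uniformly, and the same holds for the curves $\partial B_j$. The resulting correspondence commutes with the dynamics by continuity. Finally, embeddings of a finite one-dimensional complex in the sphere that converge uniformly to the inclusion extend to homeomorphisms converging to the identity \cite{Ya}.
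\end{proof}

\begin{lemma}[Limits]
\label{Lem_Limit}
Let $f_k$ be normalized Newton maps of degree $d$ satisfying \eqref{Star}, such that $\Delta_N(f_k)\sm\{\infty\}$ is connected for some $N$ independent of $k$. Suppose that each index $i$ satisfies one of the following:
\begin{enumerate}
\item[(a)] there is $J$ such that $f_k^J(c_{i,k})$ is a fixed point for all $k$;
\item[(b)] no $c_{i,k}$ is in the basin of a root, and for every $j\geq0$ there is $n$ such that $f_k^j(c_{i,k})$ lies in a bounded face of $\Delta_n(f_k)$ for all large $k$.
\end{enumerate}
Then a subsequence converges to a Newton map $f$ of degree $d$ that satisfies \eqref{Star}, and the conclusion of Lemma \ref{Lem_Persist} holds along it.
\end{lemma}
\begin{proof}
By Theorem \ref{Thm_Bounded}, the roots stay apart and lie in a fixed disk $\{|z|\leq R\}$. So we may assume that $f_k\to f$ with $f$ of degree $d$, and that $c_{i,k}\to c_i$.

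Fix $n$, take $A$ from Lemma \ref{Lem_Gap}, and let $w$ be a point in a face of $\Delta_n(f_k)$ with $|w|>AR$. Follow the circle $\{|z|=|w|\}$ from $w$ to its first point in $\Delta_n(f_k)$. By the lemma, this is an interior point of an edge of $\Delta(f_k)$, so the face is unbounded. Thus all bounded faces of $\Delta_n(f_k)$ lie in $\{|z|\leq AR\}$.

In case (b), it follows that $f^j(c_i)\neq\infty$ for all $j$. Moreover, $c_i$ is not in the basin of a root, because that is an open condition. In case (a), $f^J(c_i)$ is fixed. Hence $f$ satisfies \eqref{Star} and Lemma \ref{Lem_Persist} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Straightening in Compact Families}
\label{Sec_Straight}

\subsection{Polynomial-Like Maps over a Schema}
A \emph{schema} is a finite set $S$ with a map $\sigma:S\to S$ and degrees $\delta_s\geq1$, such that every cycle contains an element of degree at least $2$. A \emph{polynomial over $S$} is a map $P(s,z)=(\sigma s,P_s(z))$ of $S\times\C$, where $P_s$ is monic and centered of degree $\delta_s$. It belongs to $\Conn(S)$ if all critical orbits are bounded. In that case there are B\"ottcher coordinates $\Phi_s(z)=z+O(1/z)$ on the complements of the filled Julia sets, with $\Phi_{\sigma s}\circ P_s=\Phi_s^{\delta_s}$. By Koebe's theorem, the filled Julia sets lie in $\{|z|\leq2\}$, so $\Conn(S)$ is bounded.

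A \emph{polynomial-like map over $S$} consists of proper holomorphic maps $f:V'_s\to V_{\sigma s}$ of degree $\delta_s$ between Jordan domains with $C^3$ boundaries and $\ol{V'_s}\subset V_s$. We require $f$ to extend holomorphically across $\partial V'_s$ without critical points there. We view $f:V'\to V$ as a partially defined map of $S\times\C$. Its set of non-escaping points is $K=\bigsqcup K_s$. We call $f$ \emph{connected} if $K$ contains all critical points.

\begin{definition}[Marking]
A \emph{marking} of a connected map $f$ consists of points $x_s\in V'_s\sm K_s$ and paths $\ell_s$ in $V_{\sigma s}\sm K_{\sigma s}$ from $x_{\sigma s}$ to $f(x_s)$. It singles out a lift $\widetilde f$ of $f$ between the universal covers of the sets $\C\sm K_s$ based at the points $x_s$. A conjugacy $\psi$ from $f$ to $P\in\Conn(S)$, defined near $K$, \emph{respects the marking} if the functions $\arg(\Phi_s\circ\psi)$ have continuous branches $a_s$ on these covers such that
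\begin{equation}
\label{Eq_Marking}
a_{\sigma s}\circ\widetilde f=\delta_s\,a_s\;.
\end{equation}
\end{definition}

A deep pull-back of $\ol V$ consists of closed disks $D_s\supset K_s$ that avoid the marking. This persists under small perturbations. With $D_s$ in place of $K_s$, the lift $\widetilde f$ is thus defined for all nearby maps, connected or not, and we call these maps marked as well. A family of marked maps is \emph{continuous} if the maps, the boundary curves (in the $C^3$ topology) and the markings vary continuously.

The straightening theorem \cite{DH1}, \cite[Theorem A]{IK} says that a connected marked map $f$ is hybrid conjugate, respecting the marking, to exactly one $\chi(f)\in\Conn(S)$. Here hybrid means quasiconformal with $\bar\partial\psi=0$ almost everywhere on $K$. The conventions of \cite{IK} differ from ours in two inessential ways. First, all degrees there are at least $2$, which is achieved by deleting the other elements of $S$ and composing. Second, markings there are invariant systems of accesses to $K$. Our $\widetilde f$ has exactly one invariant system of points on the lifted circles of prime ends, and \eqref{Eq_Marking} says that $\psi$ sends the corresponding accesses to those of angle $0$.

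\subsection{Damped Straightening}
In this subsection, $(f_\lambda)$ is a continuous family of marked maps over a compact metric space. Fix $\kappa\geq 2$ and put
\[
b_s=\sum_{j\geq0}(\delta_s\delta_{\sigma s}\cdots\delta_{\sigma^js})^{-1}\;,\qquad r_s=e^{\kappa b_s}>1\;.
\]
Then $r_s^{\delta_s}=e^\kappa r_{\sigma s}$.

\begin{lemma}[Tubing]
There are uniformly quasiconformal homeomorphisms $T_s:\C\sm V'_s\to\{|w|\geq r_s\}$ that map $\C\sm\ol{V_s}$ conformally onto $\{|w|>e^\kappa r_s\}$, such that branches $a_s$ of $\arg T_s$ satisfy \eqref{Eq_Marking} over $\partial V'_s$. These maps, and their derivatives off the boundary curves, depend continuously on $\lambda$.
\end{lemma}
\begin{proof}
Outside $V_s$, the map $T_s$ is determined up to rotation, so the function $a_s$ on the universal cover is determined up to a real additive constant. Continuous choices exist locally in $\lambda$, and a partition of unity gives a global one. Over $\partial V'_s$, define $a_s$ by \eqref{Eq_Marking} and put $T_s=r_se^{ia_s}$. This is a diffeomorphism of $\partial V'_s$ onto a circle. Now uniformize $V_s\sm\ol{V'_s}$ by a straight cylinder, and interpolate $\log|T_s|$ and $a_s$ linearly along its vertical segments. The result is a diffeomorphism, because $a_s$ has positive derivative along both boundary lines. Conformal maps between domains bounded by $C^3$ curves depend continuously on the curves in the $C^1$ topology up to the boundary. This gives continuity, and compactness bounds the dilatation.
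\end{proof}

Extend $f_\lambda$ to a quasiregular map $F_\lambda$ of $S\times\C$ by setting $F_\lambda=T_{\sigma s}^{-1}\circ T_s^{\delta_s}$ outside $V'_s$. Let $\mu$ be the invariant Beltrami coefficient that equals that of $T$ outside $V'$ and vanishes on $K$. Let $\tau(z)\geq0$ be the number of steps that $z\notin K$ needs to leave $V'$. For $0<t\leq1$, define
\[
\mu_t=t^{\tau}\mu\;,\qquad \mu'_t=F_\lambda^*\mu_t=t^{\max(\tau-1,0)}\mu\;,
\]
both zero on $K$. Let $\psi_{\lambda,t}$ and $\psi'_{\lambda,t}$ be the homeomorphisms of $S\times\C$ with these Beltrami coefficients, normalized to be $T+o(1)$ at infinity. Put
\[
Q_{\lambda,t}=\psi_{\lambda,t}\circ F_\lambda\circ(\psi'_{\lambda,t})^{-1}\;.
\]

\begin{lemma}[Damped Straightening]
\label{Lem_Damped}
Each $Q_{\lambda,t}$ is a polynomial over $S$, and the following hold.
\begin{enumerate}
\item For fixed $t<1$, the maps $\psi_{\lambda,t}$, $\psi'_{\lambda,t}$ and $Q_{\lambda,t}$ are continuous in $\lambda$.
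\item If $z\notin V_s$ and $z'\in V'_s$, then $|\psi_{\lambda,t}(z)-\psi_{\lambda,t}(z')|\geq e^\kappa-5$.
\item Let $\lambda_k\to\lambda$ and $t_k\to1$. Along a subsequence, $\psi_{\lambda_k,t_k}$ and $\psi'_{\lambda_k,t_k}$ converge to the same quasiconformal map $\psi$, and $Q_{\lambda_k,t_k}$ converges to $Q=\psi\circ F_\lambda\circ\psi^{-1}$. If $Q\in\Conn(S)$, then $f_\lambda$ is connected and $\psi$ respects the marking.
\item If $f_\lambda$ is connected, then $Q_{\lambda,1}=\chi(f_\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $Q_{\lambda,t}$ is holomorphic by construction. Both $\psi_{\lambda,t}\circ T_s^{-1}$ and $\psi'_{\lambda,t}\circ T_s^{-1}$ are univalent on $\{|w|>r_s\}$ and of the form $w+O(1/w)$. So $Q_{\lambda,t}$ is monic and centered. A univalent map of this form omits only points of modulus at most $2r_s$, and hence moves points by at most $3r_s$, by the maximum principle. This gives (2).

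For (1), let $\lambda\to\lambda_0$. The iterated preimages of the boundary curves for $\lambda_0$ have measure zero. At any other point that escapes for $\lambda_0$, both $\tau$ and $\mu$ converge. At a point that does not escape for $\lambda_0$, the escape time tends to infinity, so $\mu_t$ and $\mu'_t$ tend to zero. Thus the coefficients converge almost everywhere, and the normalized solutions converge.

For (3), the normalized maps lie in a compact family, and $\|\mu_t-\mu'_t\|_\infty\leq1-t$. So the two limits differ by a conformal map $z+O(1/z)$, which is the identity. If $Q\in\Conn(S)$, then no critical point of $f_\lambda$ escapes, and uniqueness of B\"ottcher coordinates gives $\Phi_s\circ\psi=T_s$ outside $V'_s$. Hence \eqref{Eq_Marking} holds over $\partial V'_s$, and by continuity over $V'_s\sm K_s$. For $t=1$ we have $\psi_{\lambda,1}=\psi'_{\lambda,1}$, and this is a hybrid conjugacy. The same argument then gives (4).
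\end{proof}

\subsection{The Degree Argument}

\begin{theorem}[Compact Families]
\label{Thm_Full}
Let $m=\sum_s(\delta_s-1)\geq1$, let $\Lambda\subset\C^{q+m}$ be open, and let $\rho:\Lambda\to\C^q$ be holomorphic. Let $(f_\lambda)_{\lambda\in\Lambda}$ be a continuous family of marked maps over $S$. Suppose that $f_\lambda(z)$ is holomorphic in $(\lambda,z)$, and that the critical points, listed with multiplicity, are holomorphic functions $c_1(\lambda),\dots,c_m(\lambda)$. Assume that
\[
\RR=\{\lambda\in\Lambda:\ \rho(\lambda)=0\text{ and }f_\lambda\text{ is connected}\}
\]
is compact and contains a parameter $\lambda_0$ at which all critical orbits are finite. Then for every $P\in\Conn(S)$ there are $\lambda\in\RR$ and a quasiconformal conjugacy from $f_\lambda$ to $P$ that respects the marking.
\end{theorem}
\begin{proof}
Choose $n_0$ so that all points $f_{\lambda_0}^{n_0}(c_i)$ are periodic. Choose an open set $O$ with $\RR\subset O\Subset\Lambda$, so small that $f_\lambda^j(c_i)\in V'$ for all $\lambda\in\ol O$ and $j\leq n_0$. On the compact set $Z=\partial O\cap\rho^{-1}(0)$, some critical point always escapes, and it does so in bounded time. So there is $n>n_0$ such that $f_{\lambda_0}^n(c_i)=f_{\lambda_0}^{n_0}(c_i)$ for all $i$, while for each $\lambda\in Z$ some $c_i$ leaves $V'$ in fewer than $n$ steps.

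Let $\mathcal P$ be the space of polynomials over $S$ with critical points labeled $\omega_1,\dots,\omega_m$, where $\omega_i$ lies over the same element of $S$ as $c_i$. A monic centered polynomial of degree at least $2$ is given by its constant term and its critical points, whose sum is zero. Hence $\mathcal P\cong\C^m$. Label the critical points of $P$, and define
\[
\Theta:\mathcal P\to\C^m\;,\qquad \Theta(Q)=\bigl(Q^n(\omega_i)-Q^{n_0}(\omega_i)\bigr)_i\;.
\]
The zeros of $\Theta$ lie over $\Conn(S)$. So there is a closed ball $\mathcal B\subset\mathcal P$ containing $P$ and $\Theta^{-1}(0)$. Now choose $\kappa$ so large that $\|\Theta\|<e^\kappa-6$ on $\mathcal B$ in the maximum norm, and apply the previous subsection to the family over $\ol O$.

Put $H(\lambda)=(F_\lambda^n(c_i)-F_\lambda^{n_0}(c_i))_i$. For $\lambda\in Z$, some $F_\lambda^n(c_i)$ is outside $V$, so $(\rho,H)$ has no zero on $\partial O$. It vanishes at $\lambda_0$. At any zero, the first $n$ iterates of all $c_i$ lie in $V'$, so $(\rho,H)$ is holomorphic nearby. The zero set is thus a compact analytic subset of $O$. It is therefore finite, and each zero has positive local degree. Hence the Brouwer degree $\deg((\rho,H),O,0)$ is positive.

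For $t<1$, put
\[
H_t(\lambda)=\bigl(\psi_{\lambda,t}(F_\lambda^n(c_i))-\psi_{\lambda,t}(F_\lambda^{n_0}(c_i))\bigr)_i\;.
\]
The map $(\rho,H_t)$ is continuous and has the same zeros as $(\rho,H)$. Near each zero, the family $\psi_{\lambda,t}$ can be deformed through homeomorphisms to the identity: scale the Beltrami coefficients to zero, then contract the remaining affine maps. This does not change the zero set, so the local degrees agree, and $\deg((\rho,H_t),O,0)>0$. By Lemma \ref{Lem_Damped}(2), we have $\|H_t\|\geq e^\kappa-5$ on $Z$.

Let $Q_t(\lambda)\in\mathcal P$ be $Q_{\lambda,t}$ with the labels $\omega_i=\psi'_{\lambda,t}(c_i)$. By Lemma \ref{Lem_Damped}(3) and compactness, $\Theta\circ Q_t-H_t\to0$ uniformly on $\ol O$ as $t\to1$. For $t$ close to $1$ we obtain
\[
\deg((\rho,\Theta\circ Q_t),O,0)>0\qquad\text{and}\qquad\|\Theta\circ Q_t\|\geq e^\kappa-6\ \text{ on }Z\;.
\]
By the second inequality, the connected set $\{0\}\times\mathcal B$ lies in one component of the complement of $(\rho,Q_t)(\partial O)$. This component contains all zeros of $\mathrm{id}\times\Theta$. The product formula for the degree \cite[\S5]{De} then shows that the positive degree above is an integer multiple of $\deg((\rho,Q_t),O,(0,P))$. So the latter is not zero, and there is $\lambda_t\in O$ with $\rho(\lambda_t)=0$ and $Q_t(\lambda_t)=P$.

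Let $\lambda$ be a limit point of $\lambda_t$ as $t\to1$. By Lemma \ref{Lem_Damped}(3), $\lambda$ lies in $\RR$ and has the required property.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Newton Tower of a Newton Map}
\label{Sec_Tower}

\subsection{Abstract Newton Towers}
The first four conditions below adapt those for abstract Newton graphs in \cite{Ru,DMRS}. The terms in the fifth are explained right after the definition.

\begin{definition}[Abstract Newton Tower]
\label{Def_Tower}
Let $\Gamma_0\subset\Gamma_1\subset\cdots$ be graphs in $\S^2$, each a subgraph of the next. Let $g$ be a self-map of their union that sends vertices to vertices and edges homeomorphically onto edges. These data form an \emph{abstract Newton tower} of degree $d\geq3$ if the following hold.
\begin{enumerate}
\item The vertices of $\Gamma_0$ are $v_0,\dots,v_d$, each edge of $\Gamma_0$ joins $v_0$ to another vertex, and $g$ maps each vertex and edge of $\Gamma_0$ to itself.
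\item For each $n\geq1$, $g|_{\Gamma_n}$ extends to an orientation-preserving branched covering $g_n$ of $\S^2$ of degree $d$ such that, for $j<n$, the component of $g_n^{-1}(\Gamma_j)$ containing $\Gamma_0$ is $\Gamma_{j+1}$.
\item The local degree at $v_0$ is $1$. For $i\geq1$, the local degree at $v_i$ exceeds the valence of $v_i$ in $\Gamma_0$ by one, and every corner of $\Gamma_0$ at $v_i$ contains an edge of $\Gamma_1$.
\item There is $N\geq1$ such that $g_N^{-1}(v_0)\subset\Gamma_N$ and $\Gamma_N\sm\{v_0\}$ is connected.
\item For every critical nest $C$ and every $j\geq0$, some face of the nest $g^j(C)$ is bounded, that is, does not have $v_0$ on its boundary.
\end{enumerate}
\end{definition}

The local degree of $g_n$ at a vertex of $\Gamma_n$ is a ratio of valences. It depends neither on the extension nor on $n$, since $g_{n+1}$ is an admissible choice of $g_n$. By (3), all edges at $v_0$ belong to $\Gamma_0$, so $\Gamma_n\sm\{v_0\}$ is connected for every $n\geq N$. A \emph{Julia vertex} is one that eventually maps to $v_0$, and the others are \emph{Fatou vertices}. Every edge has one endpoint of each kind.

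Let $n\geq N$. Every component of $g_n^{-1}(\Gamma_{n-1})$ contains a preimage of $v_0$, so $\Gamma_n=g_n^{-1}(\Gamma_{n-1})$ by (4). Hence $g_n$ maps each face of $\Gamma_n$ properly onto a face of $\Gamma_{n-1}$. The image and the degree can be read off from $g$ on the boundary.

A \emph{nest} is a sequence $C=(C_n)$ of faces $C_n$ of $\Gamma_n$ with $C_{n+1}\subset C_n$. Its image is the nest with $g(C)_{n-1}=g_n(C_n)$ for $n\geq N$. The degrees of the faces $C_n$ do not increase with $n$. Their limit is the \emph{degree} of $C$, and $C$ is \emph{critical} if its degree exceeds $1$. This completes the definition.

For $n\geq N$, the sum of $\deg-1$ over all vertices and faces of $\Gamma_n$ is $2d-2$. So there are finitely many critical vertices. Once they have all appeared, $\deg-1$ is additive under subdivision of faces, and the number of faces of degree above $1$ stabilizes. Thus there are finitely many critical nests, and for large $n$ each face of $\Gamma_n$ of degree above $1$ belongs to exactly one of them.

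\begin{definition}[Schema of a Tower]
The \emph{schema} $S$ of a tower is the union of the forward orbits of those critical nests whose orbit contains a periodic critical nest. We put $\sigma=g|_S$ and let $\delta_s$ be the degree of the nest $s$.
\end{definition}

Two towers are \emph{equivalent} if there are compatible equivalences between their graphs at all levels. A normalized Newton map satisfying \eqref{Star} \emph{agrees with $\T$ up to level $n$} if there is an equivalence $\Gamma_n\to\Delta_n$ sending $v_0,v_1,v_2$ to $\infty,0,1$. This equivalence is unique, and we use it to identify faces. By uniqueness, a map that agrees with $\T$ up to every level has Newton tower equivalent to $\T$.

\subsection{Renormalization}
\label{Sec_Renorm}
Polynomial-like restrictions of Newton maps were found in \cite{DLSS}; see also \cite{Ga}. We need a version that is determined by a finite level and varies continuously. Let $\T$ be a tower with schema $S\neq\emptyset$.

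Fix $L\geq N$ such that the faces $s_L$, $s\in S$, are distinct and bounded, and have degree $\delta_s$. If a Julia vertex were on the boundary of all faces of $s\in S$, then some iterate of $s$ would violate (5). So we can fix $L'\geq L+2$ such that no $\ol{s_{L'}}$ contains a Julia vertex of $\Gamma_{L+1}$. Then $\ol{s_{L'}}$ meets $\Gamma_{L+1}$ only in Fatou vertices.

Let $f$ agree with $\T$ up to level $L'+1$. For $L\leq n\leq L'+1$, let $Y_n(s)=s_n\sm B_n$. This is the face $s_n$ with its corners at Fatou vertices cut off, so it is a simply connected domain. The maps $f:Y_{n+1}(s)\to Y_n(\sigma s)$ are proper of degree $\delta_s$. The choice of $L'$ gives
\[
\ol{Y_{L'}(s)}\subset Y_{L+1}(s)\subsetneq Y_L(s)\;.
\]
Let $E_s$ be the union of $\ol{Y_{L'}(s)}$ and its bounded complementary components. Let $u_s$ be harmonic on the annulus $Y_L(s)\sm E_s$, equal to $0$ on $E_s$ and to $1$ on $\partial Y_L(s)$. Since the degrees agree, the preimage of $E_{\sigma s}$ in $Y_{L+1}(s)$ lies in $E_s$. So $u_{\sigma s}\circ f$ is harmonic on $Y_{L+1}(s)\sm E_s$, and the maximum principle gives $u_{\sigma s}\circ f>u_s$ there. Therefore
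\[
V_s=\{u_s<1/2\}\;,\qquad V'_s=Y_{L+1}(s)\cap f^{-1}(V_{\sigma s})
\]
are Jordan domains with analytic boundaries and $\ol{V'_s}\subset V_s$. We call $f:V'\to V$ the \emph{renormalization} of $f$. Comparing degrees again, we see that
\begin{equation}
\label{Eq_K}
K_s=\{z:\ f^j(z)\in Y_{L+1}(\sigma^js)\text{ for all }j\geq0\}\subset Y_{L'+1}(s)\;.
\end{equation}
The sets $\ol{V_s}$ contain no fixed point, so $K$ avoids the basins of the roots and the preimages of $\infty$.

To mark the renormalization, choose a Julia vertex $x_s\in\partial Y_{L'+1}(s)$ for each $s$. Let $\ell_s$ run from $x_{\sigma s}$ along $\Delta_{L'+1}$ until it first meets $\partial Y_{L'}(\sigma s)$, and then along this boundary to $f(x_s)$. These paths lie in $E_{\sigma s}\sm K_{\sigma s}$. They are edge paths in the graph $\Delta_{L'+1}\cup\partial B_{L'}$, whose combinatorial type depends only on $\T$. We make these choices once for $\T$ and use them for all $f$. If the renormalization is connected, we write $\chi(f)$ for its straightening.

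In the situation of Lemma \ref{Lem_Persist}, the boundaries of the annuli $Y_L(s)\sm E_s$ converge. So the functions $u_s$ converge locally uniformly, and their level curves $\partial V_s$ converge smoothly. Thus the marked renormalizations converge.

\begin{proof}[Proof of Theorem \ref{Thm_Tower}]
Conditions (1)--(3) hold with $g_n=f$. For large $n$, the graph $\Delta_n$ contains all poles \cite[Theorem 3.4]{DMRS} and $\ol{\Delta_n\sm\Delta}$ is connected \cite[Corollary 3.2]{DLSS}. This gives (4). By \cite[Lemma 3.4]{DLSS}, the closures of the faces of the graphs $\Delta_n$ at a given corner at $\infty$ have in common only the two fixed rays bounding that corner. If $C$ is a critical nest, some critical point $c$ lies in all its faces. Then $f^j(c)$ lies in all faces of $g^j(C)$ and not in $\Delta$. So these faces cannot all be unbounded, which is (5).

The critical points in $V'_s$ lie in all faces of $s$, hence in no $\Delta_n$. Every iterated preimage of a root lies in some $\Delta_n$, so by \eqref{Star} these critical points are outside the basins. Their orbits thus avoid $B_{L+1}$, and \eqref{Eq_K} shows that the renormalization is connected.
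\end{proof}

\begin{lemma}[Making a Conjugacy Hybrid]
\label{Lem_Hybrid}
Let $f$ agree with $\T$ up to level $L'+1$. Suppose that a quasiconformal conjugacy $\psi$ from its renormalization to $P\in\Conn(S)$ respects the marking. Then $f$ is quasiconformally conjugate to a normalized Newton map $\hat f$ that satisfies \eqref{Star}, has the same Newton tower, and has $\chi(\hat f)=P$.
\end{lemma}
\begin{proof}
Restrict the Beltrami coefficient of $\psi$ to $K$, spread it over the iterated preimages of $K$ by pulling back, and extend it by zero. The result is $f$-invariant. Let $h$ integrate it and fix $0,1,\infty$. The rational map $\hat f=h\circ f\circ h^{-1}$ fixes $\infty$ and has $d$ finite superattracting fixed points. So it is a Newton map by Head's theorem (see \cite{Ru}). Since $h$ is conformal on the basins, it respects the graphs $\Delta_n$, the disks $B_n$ and the markings. Then $\psi\circ h^{-1}$ is the required hybrid conjugacy.
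\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Abstract Newton Towers Are Realized}
\label{Sec_Real}

Fix a tower $\T$ with schema $S$, and fix $P\in\Conn(S)$. We realize a finite part of $\T$ by a postcritically finite map, insert $P$, and let the level tend to infinity.

\subsection{Thurston's Theorem}
We use the following two results, with the terminology of \cite{PT}.

\begin{theorem}[Thurston; Pilgrim and Tan]
\label{Thm_Thurston}
Let $G$ be a branched covering of $\S^2$ with at least three fixed critical points, and let $X$ be a finite forward invariant set containing its critical values.
\begin{enumerate}
\item If $(G,X)$ has no irreducible Thurston obstruction, then there are a rational map $f$ and orientation-preserving homeomorphisms $\theta_0,\theta_1$, isotopic relative to $X$, with $\theta_0\circ G=f\circ\theta_1$ {\em \cite{DH2}, \cite[Theorem 3.1]{PT}}.
\item Let $e$ be an arc in $(\S^2,X)$ that $G$ maps homeomorphically onto itself. Let $e'$ be an arc in $(\S^2,X)$ that is a lift of $e$ under an iterate of $G$ and is not isotopic to $e$. Then every irreducible obstruction has intersection number zero with $e'$ {\em \cite[Theorem 3.2]{PT}}.\qed
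\end{enumerate}
\end{theorem}

\subsection{Postcritically Finite Approximations}

\begin{proposition}[Centers]
\label{Prop_Center}
For every large $n$, there is a postcritically finite Newton map that agrees with $\T$ up to level $n$ and has the following property: each critical point outside $\Delta_n$ either is an iterated preimage of $\infty$ or lies in $K$. If $S\neq\emptyset$, its renormalization is connected.
\end{proposition}
\begin{proof}
\emph{Step 1: a topological model.}
If $C\notin S$ is a critical nest, then $g(C)\notin S$. So for large $n$, the face $g(C)_{n-1}$ differs from all $s_{n-1}$, $s\in S$. We also take $n>N$, $n>L'+1$ if $S\neq\emptyset$, and $n$ so large that every face of degree above $1$ belongs to a unique critical nest.

Choose points $y_s\in s_n$. By coning off the boundary values, redefine $g_n$ inside each $s_n$ so that $y_s\mapsto y_{\sigma s}$ and $y_s$ is the only possible critical point there. Call the new map $G$. From now on in this proof, $\Gamma_{j+1}$ denotes $G^{-1}(\Gamma_j)$ for $j\geq n$. With $j=n-1$, every critical value of $G$ is of one of three types: a vertex of $\Gamma_j$, one of the $y_s$, or a point outside $\Gamma_j\cup\bigcup_s s_{n-1}$. Call the values of the third type \emph{loose}. We remove them one at a time, increasing $j$ by one at each step.

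Let $v$ be loose and let $W$ be its face in $\Gamma_j$. This face has a corner at a Fatou vertex, which $G^j$ maps onto a corner of $\Gamma_0$ at some $v_i$, $i\geq1$. By (3), the latter corner contains an edge of $\Gamma_1$. Its other endpoint is a preimage of $v_0$ different from $v_0$. Pulling back, we find a Julia vertex $x$ of $\Gamma_{j+1}$ inside $W$. Choose a homeomorphism $h$ that is the identity on $\Gamma_j\cup\bigcup_s s_{n-1}$, preserves all faces of $\Gamma_j$, sends $v$ to $x$, and moves the other loose values off $\Gamma_{j+1}$. Replace $G$ by $h\circ G$. This changes neither $\Gamma_{j+1}=G^{-1}(\Gamma_j)$, nor the map on it, nor the map on the points $y_s$. The description of the critical values now holds for $j+1$, with one loose value less.

In the end $G$ is postcritically finite. For large $M\geq n$, every critical point is a vertex of $\Gamma_n$, a Julia vertex of $\Gamma_M$, or one of the $y_s$. Let $X$ consist of the vertices of $\Gamma_M$ and the $y_s$.

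\smallskip
\emph{Step 2: there is no obstruction.}
We argue as in \cite{Ru,DMRS}. Let $\Gamma'$ be obtained from $\Gamma_M$ by deleting $v_0$ and the open edges of $\Gamma_0$. This graph is connected by (4). Each of its edges is a lift of an edge of $\Gamma_0$ and does not end at $v_0$. By Theorem \ref{Thm_Thurston}(2), a curve of an irreducible obstruction can be isotoped off $\Gamma'$. But the points $v_0$ and $y_s$ lie in different faces of $\Gamma'$, so each face is a disk with at most one point of $X$. The curve would be peripheral, which is impossible.

Theorem \ref{Thm_Thurston}(1) thus provides $f,\theta_0,\theta_1$. Normalize so that $\theta_0$ sends $v_0,v_1,v_2$ to $\infty,0,1$. Then $f$ is postcritically finite, fixes $\infty$ and has $d$ finite superattracting fixed points. So it is a Newton map.

\smallskip
\emph{Step 3: the fixed edges are internal rays.}
Let $e$ be an edge of $\Gamma_0$. The arc $\alpha=\theta_0(e)$ runs from $\infty$ to a root $\xi$. Relative to $X'=\theta_0(X)$, it is isotopic to its lift $\theta_1(e)$. We may assume that $\alpha$ is smooth. Remove a short final segment in $U_\xi$, call the rest $\gamma_0$, and let $\gamma_j$ be its lift under $f^j$ starting at $\infty$. Note that $U_\xi\cap X'=\{\xi\}$. The isotopy gives a smooth path $\beta_0$ in $U_\xi\sm\{\xi\}$ such that $\gamma_0\beta_0$ is homotopic to $\gamma_1$, through paths that meet $X'$ only at their initial point. Lifting, we get paths $\beta_j$ in $U_\xi\sm\{\xi\}$ with $f(\beta_{j+1})=\beta_j$ and $\gamma_j\beta_j\simeq\gamma_{j+1}$.

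Away from the superattracting cycles, $f$ uniformly expands its orbifold metric \cite[\S19]{Mi}. So the lengths of $\gamma_j$ and $\beta_j$ decay exponentially. Hence $\beta=\beta_0\beta_1\cdots$ lands at $\infty$, and $\gamma_0$ is homotopic to the reverse of $\beta$. In a logarithmic B\"ottcher coordinate, the $\beta_j$ are the successive preimages of $\beta_0$ under a lift of $f$. This lift is a dilation of the half-plane about a boundary point, and the geodesic it preserves projects to a fixed ray. So $\beta$ stays at bounded hyperbolic distance from that ray. Hyperbolic segments of bounded length become spherically small near $\partial U_\xi$, so the geodesic homotopy extends to the endpoint $\infty$. It follows that $\alpha$ is homotopic, and hence isotopic, to a fixed ray.

Two edges of $\Gamma_0$ with the same endpoints are not isotopic relative to $X$, since by (3) there is a vertex of $\Gamma_1$ on either side. Also by (3), the number of edges at $v_i$ equals the number of fixed rays at $\theta_0(v_i)$. So after an isotopy relative to $X$ we have $\theta_0(\Gamma_0)=\Delta$.

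\smallskip
\emph{Step 4: the graphs agree.}
Lifting the isotopy repeatedly gives homeomorphisms $\theta_j$ that agree on $X$ and satisfy $\theta_j\circ G=f\circ\theta_{j+1}$. A fixed ray is its own lift at $\infty$, so $\theta_j(e)=\theta_0(e)$ for all edges $e$ of $\Gamma_0$. Hence $\theta_M$ and $\theta_{M+1}$ both map $\Gamma_M$ onto $\Delta_M$, and they induce the same isomorphism. The relation $\theta_M\circ G=f\circ\theta_{M+1}$ shows that it is an equivalence. The points $\theta_M(y_s)$ lie in the faces $s_n$, are mapped among themselves, and are not in the basins of the roots. So they lie in $K$ by \eqref{Eq_K}. This proves the assertions about critical points.
\end{proof}

\subsection{Inserting the Polynomial}

\begin{proposition}[Tuning at a Finite Level]
\label{Prop_Tuning}
For every large $n$, there is a Newton map $f_n$ that satisfies \eqref{Star}, agrees with $\T$ up to level $n$ and has $\chi(f_n)=P$, and for which no critical point outside $\Delta_n$ lies in the basin of a root.
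\end{proposition}
\begin{proof}
If $S=\emptyset$, take the map of Proposition \ref{Prop_Center}. Now let $S\neq\emptyset$. For $\lambda=(c_1,\dots,c_{d-2})\in\C^{d-2}$, define $p_\lambda$ by
\[
p_\lambda''(z)=\prod_i(z-c_i)\;,\qquad p_\lambda(0)=p_\lambda(1)=0\;.
\]
On the open set where $p_\lambda$ has simple roots, its Newton maps $f_\lambda$ form a holomorphic family of degree $d$. Write the map of Proposition \ref{Prop_Center} as $f_{\lambda_0}$. Order the coordinates so that $c_i\in K_{s(i)}$ for $i\leq m=\sum_s(\delta_s-1)$. The remaining $q=d-2-m$ coordinates are vertices of $\Delta_M$ for some $M\geq n$.

Let $\RR$ be the set of all $\lambda$ with the following properties:
\begin{itemize}
\item $f_\lambda$ has degree $d$ and satisfies \eqref{Star};
\item there is an equivalence $\Delta_M(f_{\lambda_0})\to\Delta_M(f_\lambda)$ that fixes $\infty,0,1$ and matches the points $c_i$ for $i>m$;
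\item $c_i\in K_{s(i)}$ for $i\leq m$.
\end{itemize}
Lemma \ref{Lem_Limit} applies to any sequence in $\RR$: case (a) holds for $i>m$, and case (b) holds for $i\leq m$ because the faces $s_L$ are bounded. The graphs and the marked renormalizations converge along a subsequence, so the limit is in $\RR$. Hence $\RR$ is compact, and the marked renormalizations form a continuous family over it.

Parametrize the curves $\partial V_s$ continuously over $\RR$, for instance by the exterior Riemann maps with positive derivative at infinity. The extension theorem for Banach space valued maps \cite[\S7]{De} extends these parametrizations, and the markings, to a neighborhood $\Lambda$ of $\RR$; we adjust the endpoints of the paths by short segments. Let $V'_s$ be the component of $f_\lambda^{-1}(V_{\sigma s})$ containing $x_s$. For small $\Lambda$, this gives a continuous family of marked maps over $S$ with critical points $c_1,\dots,c_m$, and no $\ol{V_s}$ contains a root. For $i>m$, put $\rho_i(\lambda)=p_\lambda(f_\lambda^M(c_i))$ if $c_i$ is a Fatou vertex at $\lambda_0$, and $\rho_i(\lambda)=1/f_\lambda^M(c_i)$ otherwise. For small $\Lambda$, this defines a holomorphic map $\rho:\Lambda\to\C^q$ that vanishes on $\RR$.

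We claim that, after shrinking $\Lambda$, every zero of $\rho$ whose polynomial-like map is connected belongs to $\RR$. Let $\lambda_k$ be such zeros, with $\lambda_k\to\lambda\in\RR$. Under $f_{\lambda_k}$, the points $c_i$ with $i>m$ are fixed after $M$ steps, and those with $i\leq m$ stay in $V$. So $f_{\lambda_k}$ satisfies \eqref{Star}, and Lemma \ref{Lem_Persist} applies. For large $k$ it gives the equivalence at level $M$. For $i>m$, the point $c_i$ at $\lambda_k$ is an $M$-th preimage of a fixed point close to the vertex $c_i$ at $\lambda$, so it is the corresponding vertex. Finally, $\ol{V'_s}\subset Y_{L+1}(s)$ holds at $\lambda$, hence at $\lambda_k$ for large $k$. So \eqref{Eq_K} gives $c_i\in K_{s(i)}$ for $i\leq m$. Thus $\lambda_k\in\RR$ for large $k$, and the claim follows from compactness of $\RR$.

All hypotheses of Theorem \ref{Thm_Full} now hold. We obtain $\lambda\in\RR$ and a quasiconformal conjugacy from the renormalization of $f_\lambda$ to $P$ that respects the marking. Lemma \ref{Lem_Hybrid} turns $f_\lambda$ into a map $f_n$ with $\chi(f_n)=P$. Its critical points outside $\Delta_n$ lie in $K$ or are Julia vertices, so they are not in the basins.
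\end{proof}

\subsection{The Realization of Abstract Newton Towers}

\begin{proof}[Proof of Theorem \ref{Thm_Realization}]
Consider the maps $f_n$ of Proposition \ref{Prop_Tuning}. For large $n$, each point $c_{i,n}$ either corresponds to one of the finitely many critical vertices of $\T$, or lies in the face $C_n$ of one of the finitely many critical nests $C$. Pass to a subsequence along which this vertex or nest depends only on $i$.

A vertex gives case (a) of Lemma \ref{Lem_Limit}. In the case of a nest $C$, the point $c_{i,n}$ is not in the basin of a root. Given $j$, condition (5) provides a bounded face $g^j(C)_l$, and for large $n$ we have
\[
f_n^j(c_{i,n})\in g^j(C)_{n-j}\subset g^j(C)_l\;.
\]
This is case (b). So a further subsequence converges to a Newton map $f$ of degree $d$ that satisfies \eqref{Star}. For each $l$ and large $n$, the graph $\Delta_l(f)$ is equivalent to $\Delta_l(f_n)$ by an equivalence fixing $\infty,0,1$. Hence $f$ agrees with $\T$ up to every level. If $S=\emptyset$, we are done.

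Otherwise, the marked renormalizations of these $f_n$ and of $f$ form a continuous family over a compact space. By Lemma \ref{Lem_Damped}(4), the polynomial associated with $f_n$ at $t=1$ is $P$. Lemma \ref{Lem_Damped}(3), with all $t_k=1$, gives a quasiconformal conjugacy from the renormalization of $f$ to $P$ that respects the marking. By Lemma \ref{Lem_Hybrid}, we can deform $f$, keeping its tower, so that $\chi(f)=P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Classification}]
In view of Theorems \ref{Thm_Tower} and \ref{Thm_Realization}, only uniqueness remains, and this is the theorem of Drach and Schleicher \cite[Theorem B]{DS}. It concerns two attracting-critically-finite Newton maps with the same Newton graphs at all levels. It states that they are affinely conjugate if both are non-renormalizable, or if there is a bijection between their domains of renormalization that respects the hybrid classes of the little Julia sets and their combinatorial position.

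The puzzle used there is cut out by Newton graphs and equipotentials, so the little filled Julia sets are the $K_s$ with $s$ periodic. If two maps realize $(\T,P)$, these sets correspond through the nests. Composing the two straightenings gives a hybrid conjugacy over all of $S$, including its strictly preperiodic elements. It respects the markings, which are drawn in the same way in the Newton graphs of both maps, and so it preserves combinatorial position.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_All}]
Let $p(z)=z^d-(d-1)z+(d-1)$. A common zero of $p$ and $p'$ would satisfy both $z^{d-1}=(d-1)/d$ and $z=d/(d-1)$, so the roots are simple. The only zero of $p''$ is $0$, and the Newton map exchanges $0$ and $1$. So this map satisfies \eqref{Star}, and its tower has exactly one critical nest, of degree $d-1$ and period at most $2$. The period is not $1$, because a polynomial-like map has a fixed point while $V_s$ contains none. Hence $S$ is a cycle of length $2$ with degrees $d-1$ and $1$. Then $\Conn(S)$ is the connectedness locus of monic centered polynomials of degree $d-1$, and Theorem \ref{Thm_Realization} applies.
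\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
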